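# Dense branching of solutions of nonlinear ODEs: second order equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the equations $y''=P(x,y)$, where $P$ is a monic polynomial in $y$ of degree at least two with entire coefficients. We prove the following alternative. Either the equation is autonomous or reduces to the first, second or fourth Painlevé equation, or its phase space $\mathbb C^3$ contains an open set in which every solution is dense and the dynamics is ergodic. Thus the Painlevé equations are the only nonautonomous members of the class with a single-valued meromorphic constant of motion. For polynomial coefficients satisfying a nondegeneracy condition at infinity, all but finitely many solutions are dense in the whole of $\mathbb C^3$. We also answer a question of Filipuk and Halburd on the accumulation of movable singularities.

## 1. Introduction

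Every differential equation has a full set of local constants of motion, but their analytic continuations are usually branched. Costin, Huang and Fauvet [5] described the general solution of a first order equation near an irregular singular point by asymptotic constants of motion, one for each type of loop traced by the dependent variable. They outlined an extension to second order, which was carried out for the first Painlevé equation in [4]. In their picture, an equation is integrable when these constants fit together into single-valued ones. This leaves two questions. For which equations does that happen, and what do the solutions do when it does not?

The expected answers are old. Since Kowalevski and Painlevé, integrability has been associated with the absence of movable branch points. Kruskal proposed that nonintegrability shows itself as *dense branching*: the values of one solution at one point, on all sheets, fill out a region [13]. We establish this picture for the equations $y''=P(x,y)$ that are polynomial in $y$ and have no finite fixed singularities.

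As an illustration, take
$$y''=y^n-x. \tag{1}$$
For $n=2$ this is the first Painlevé equation, and all solutions are meromorphic. For $n\ge3$ we show that *every* solution, continued analytically, passes arbitrarily close to *every* point $(x,y,y')\in\mathbb C^3$.

As in [4, 5], we follow a solution while $y$ runs around a loop. The difference is that all loops are used together. Their return maps generate a Lie algebra. If it is infinite dimensional, the solutions are densely branched. If it is finite dimensional and the equation is not autonomous, the potential is a Chebyshev polynomial to leading order. The asymptotic constants of motion then force its degree to be $3$, $4$ or $6$.

### 1.1. Local versus global branching

Dense branching has been proved for perturbations of linear equations with regular singular points by R. Costin and Kruskal [7]; see also [6]. The relation between the Painlevé property and reduction to an integrable form is discussed in [3]. Differential Galois methods (see [2]) test solvability by classical functions, which the Painlevé equations themselves lack.

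Local expansions at singularities do not decide the question either. For a large class of equations, including (1) with $n\ge4$, all singularities reached along paths of finite length are algebraic [9, 21]. Halburd [12] obtains necessary conditions for all solutions to be finitely valued. Infinite branching, however, is compatible with a constant of motion, as autonomous equations show.

On the dynamical side, Shcherbakov and Nakai [16] proved density theorems for nonsolvable groups of germs in one variable. For germs tangent to the identity in several variables, the general results known to us give recurrence rather than density [19, 20]. Loray and Rebelo [14] obtain density in higher dimension when a contracting germ is present.

We borrow the use of long commutators from Ghys [10], and renormalization by a contraction from [14, 16]. Our maps preserve area, so the contraction has to be produced by moving towards infinity while steering the derivative. A related steering of derivatives appears in [8].

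### 1.2. Normalization and definitions

After rescaling $y$ and translating it by an entire function of $x$, the equation becomes
$$y''=\partial_yV(x,y),\qquad V=y^N+\sum_{j=1}^{N-2}a_j(x)y^j,\qquad N\ge3, \tag{2}$$
with entire $a_j$. We write $v=y'$ and $p=\frac12+\frac1N$.

**Definition 1.** A *leaf* is a maximal connected integral curve of $\partial_x+v\partial_y+\partial_yV\,\partial_v$ in $\mathbb C^3$, that is, the graph of all branches of one solution. A set is *invariant* if it is a union of leaves. The equation is *ergodic* on an invariant open set $\mathcal W$ if each measurable invariant subset of $\mathcal W$ has zero or full Lebesgue measure in $\mathcal W$.

When the $a_j$ are polynomials, not all constant, put
$$s=\max_j\frac{\deg a_j}{N-j}.$$
Let $V_0$ be the part of $V$ of highest weight when $x$ and $y$ have weights $1$ and $s$.

### 1.3. The return maps and their Lie algebra

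For integers $\sigma\ge0$ and $\tau>0$, with $\tau$ even, let
$$V_\epsilon(x,y)=\epsilon^{N\tau}V(\epsilon^{-\sigma}x,\epsilon^{-\tau}y),\qquad \kappa=\sigma+\tau(N-2)/2.$$
We use two scalings, and in both $V_\epsilon$ is polynomial in $\epsilon$.

* **(L)** Large $x$. The $a_j$ are polynomials, not all constant, $\tau/\sigma=s$, and $V_0$ is as above.
* **(H)** High energy. Here $\sigma=0$, $\tau=2$ and $V_0=y^N$.

For $\epsilon>0$, equation (2) is equivalent by rescaling to
$$\dot y=v,\qquad \dot v=\partial_yV_\epsilon,\qquad \dot x=\epsilon^\kappa. \tag{3}$$
With $E=v^2/2-V_\epsilon$ this gives
$$\frac{dx}{dy}=\frac{\epsilon^\kappa}{v},\qquad \frac{dE}{dy}=-\frac{\epsilon^\kappa\,\partial_xV_\epsilon}{v}. \tag{4}$$
At $\epsilon=0$ the point $z=(x,E)$ is constant, and the motion takes place on the affine curve $C_z:\ v^2=2(E+V_0(x,y))$.

Let $\Sigma$ be the set of $z$ for which $C_z$ is smooth and $E\ne0$; in (L) we also require $x\ne0$. Its universal cover $\tilde\Sigma$ parametrizes the transversal $y=0$, $v=\sqrt{2E}$. The dilations $\delta_\lambda(x,E)=(\lambda^\sigma x,\lambda^{N\tau}E)$, $\lambda>0$, act on $\tilde\Sigma$, and we denote their generator by $\mathcal E$. The point $z$ at scale $\epsilon$ and the point $\delta_\lambda^{-1}z$ at scale $\epsilon/\lambda$ are the same point of the original phase space.

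We use these classical facts about a smooth $C_z$.

* The forms $y^jdy/v$, $0\le j\le N-2$, are a basis of $H^1(C_z,\mathbb C)$.
* An exact form $Q(y)dy/v$, with $Q$ a polynomial, equals $d(fv)$ for a polynomial $f$.
* The forms with $j<N/2-1$ are a basis of the holomorphic differentials on the compactification. In particular, the periods of $dy/v$ span $\mathbb C$ over $\mathbb R$.

Integrating (3) along a loop $\gamma$ of $C_z$ gives a return map $h_\gamma=h_{\gamma,\epsilon}$. On compact subsets of $\tilde\Sigma$ it is holomorphic in $(z,\epsilon)$ for small $\epsilon$. It preserves $dx\wedge dE$, since (4) is Hamiltonian, and
$$h_\gamma=\mathrm{id}+\epsilon^\kappa X_{Z_\gamma}+O(\epsilon^{\kappa+1}),\qquad Z_\gamma=\oint_\gamma v\,dy,\qquad X_Z=Z_E\partial_x-Z_x\partial_E. \tag{5}$$
Let $\mathcal P$ be the complex span of the $Z_\gamma$. Its elements are homogeneous of weight $\tau(N+2)/2$.

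Let $h_1,\dots,h_{N-1}$ be the return maps of generators of $\pi_1(C_z)$. A *word* is a composition of the $h_i^{\pm1}$. Each $h_i$ has a logarithm, which is a formal series in $\epsilon$ whose coefficients are divergence-free holomorphic vector fields on $\tilde\Sigma$.

**Definition 2.** Let $\mathfrak g$ be the real Lie algebra generated by the $\log h_i$. Let $\mathfrak h_k$ be the space of fields $X$ such that $\mathfrak g$ contains an element $\epsilon^kX+O(\epsilon^{k+1})$. Put $\mathfrak h=\bigoplus_k\mathfrak h_k$. Let $\mathcal H$ be the pseudogroup generated by the real-time flows of the fields in the $\mathfrak h_k$.

Each $\mathfrak h_k$ is finite dimensional, $[\mathfrak h_k,\mathfrak h_l]\subset\mathfrak h_{k+l}$, and $[\mathcal E,X]=-kX$ on $\mathfrak h_k$. Also, $\mathfrak h$ is finite dimensional exactly when $\mathfrak g$ is.

By the Campbell–Hausdorff formula, $\mathfrak h$ does not depend on the generators. Moving the base point on $C_z$ conjugates the return maps by a map $\mathrm{id}+O(\epsilon)$, which does not change $\mathfrak h$ either. Hence deck transformations of $\tilde\Sigma$ preserve $\mathfrak h$. The same remarks apply to the leading terms of the complex span $\mathbb C\mathfrak g$.

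## 2. Main results

### 2.1. The alternative

Call (2) *exceptional* if it is autonomous, or if an affine change of $x$ and a rescaling of $y$ turn it into one of
$$y''=6y^2+x,\qquad y''=2y^3+xy+\alpha,\qquad y''=\tfrac34y^5+2xy^3+(x^2-\alpha)y. \tag{6}$$
The first two are $P_{\rm I}$ and $P_{\rm II}$. In the third, $y^2$ solves $P_{\rm IV}$ with second parameter zero.

**Theorem 3.** *If (2) is not exceptional, there is a nonempty invariant open set $\mathcal W\subset\mathbb C^3$ such that every leaf in $\mathcal W$ is dense in $\mathcal W$, and the equation is ergodic on $\mathcal W$.*

Thus the values $(y(x_0),y'(x_0))$ of the branches of any one solution in $\mathcal W$ are dense in the slice $\mathcal W\cap\{x=x_0\}$.

**Corollary 4.** *Equation (2) has a nonconstant constant of motion meromorphic in $\mathbb C^3$ if and only if it is exceptional.*

No growth condition is imposed on the constant of motion.

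### 2.2. Density in the whole phase space

**Theorem 5.** *Let the $a_j$ be polynomials, not all constant. Assume that $U=V_0(1,\cdot)$ has $N-1$ distinct critical values. If $s=1/2$, assume also that $a_{N-2}$ is constant.*

*Then the equation is ergodic on $\mathbb C^3$, and all leaves except at most $N-1$ are dense in $\mathbb C^3$. A solution that is not dense has a branch given at infinity by a convergent Puiseux series $y=x^s(u_0+o(1))$, with $U'(u_0)=0$.*

The theorem covers $y''=6y^2+f(x)$ for every polynomial $f$ of degree at least two. It also covers $y''=y^n+f(x)$ for every $n\ge3$ and every nonconstant polynomial $f$. The solutions $y=\pm x$ of $y''=y^2-x^2$ show that the bound $N-1$ can be attained.

## 3. Proofs and further results

### 3.1. From return maps to flows

**Lemma 6.** *(i) Let $X\in\mathfrak h_k$, and let its flow $\phi^t$ be defined near a compact set $K$ for $|t|\le T$. For each such $t$ and each small $\epsilon>0$, some word differs from $\phi^t$ on $K$ by $O(\epsilon)$. Along the corresponding path in a leaf, $x$ stays within $O(\epsilon)$ of the $x$-projection of the trajectory of $X$. Both estimates are uniform in $t$.*

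*(ii) If $\dim\mathfrak g=\infty$, there are words, fixed independently of $\epsilon$, of the form $\mathrm{id}+\epsilon^kY+O(\epsilon^{k+1})$ with $Y\not\equiv0$ and $k$ arbitrarily large.*

*Proof.* (i) Let $G$ be the simply connected free nilpotent real Lie group of step $k$ on $N-1$ generators. The subgroup $\Gamma$ that they generate is discrete, cocompact and Zariski dense (Malcev; see [18, Ch. II]). Sending the generators to the $h_i$ defines a homomorphism $\pi$ from $G$ to the group of series $\mathrm{id}+O(\epsilon)$ modulo $\epsilon^{k+1}$. Its coefficients are polynomial on $G$. By the definition of $\mathfrak h_k$, some $g\in G$ has $\pi(g)=\mathrm{id}+\epsilon^kX$.

Write $g^m=b_m\gamma_m$, with $\gamma_m\in\Gamma$, with $b_m$ in a fixed compact set, and with $b_0=\gamma_0=1$. The elements $\gamma_{m+1}\gamma_m^{-1}=b_{m+1}^{-1}gb_m$ range over a finite subset of $\Gamma$. Represent them by words $s_m$ from a finite list. Let $\hat b_m$ be the polynomial in $\epsilon$ of degree at most $k$ that represents $\pi(b_m)$. Uniformly in $m$ and on compact sets,
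$$\hat b_m=\mathrm{id}+O(\epsilon),\qquad \hat b_{m+1}\circ s_m\circ\hat b_m^{-1}=\mathrm{id}+\epsilon^kX+O(\epsilon^{k+1}).$$
These maps are Euler steps of length $\epsilon^k$, and their composition telescopes. The usual error estimate gives
$$s_{m-1}\circ\dots\circ s_0=\phi^{m\epsilon^k}+O(\epsilon)\qquad(0\le m\epsilon^k\le T).$$
During each $s_m$, the variable $x$ moves by $O(\epsilon)$. For negative $t$, use $-X$.

(ii) An $l$-fold commutator of words is $\mathrm{id}+O(\epsilon^l)$. Suppose that all of them were trivial for some $l$. By Zariski density, the same would hold in $\pi(G)$ for every $k$. Then $\mathfrak g$ would be nilpotent and finitely generated, hence finite dimensional. ∎

### 3.2. From flows to dense leaves

Call $z\in\tilde\Sigma$ *full* if the 1-jets at $z$ of the fields in $\mathfrak h$ fill the whole space $\mathbb C^2\oplus\mathfrak{sl}_2(\mathbb C)$.

**Proposition 7.** *Suppose that $\dim\mathfrak g=\infty$ and that full points exist. Then the conclusion of Theorem 3 holds. Moreover, there is a ball $\mathbb B\subset\tilde\Sigma$ such that, at every small scale $\epsilon$, $\mathcal W$ is the union of the leaves that meet $\mathbb B$.*

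*Proof.* Let $c=(\sigma+N\tau)/2$. Choose a word $g_\epsilon=\mathrm{id}+\epsilon^kY+\cdots$ with $k>c$, and a full point $z_0$ with $Y(z_0)\neq0$.

Apply the inverse function theorem to a composition of ten flows whose generators have independent jets at $z_0$. It shows that the pairs $(\psi(z_0),D\psi(z_0))$, $\psi\in\mathcal H$, cover a neighborhood of $(z_0,I)$ in $\mathbb C^2\times SL_2(\mathbb C)$. This has two consequences.

* Every matrix in $SL_2(\mathbb C)$ is the derivative at $z_0$ of an element of $\mathcal H$ fixing $z_0$.
* For some $\lambda>1$ there is $\psi\in\mathcal H$ with $\psi(z_0)=\delta_\lambda z_0$ and $D\psi(z_0)=\lambda^{-c}\delta_\lambda$.

Thus $f=\delta_\lambda^{-1}\psi$ fixes $z_0$ with derivative $\mu I$, where $\mu=\lambda^{-c}<1$.

Fix a small $\epsilon$ and let $\epsilon_j=\epsilon\lambda^{-j}$. By Lemma 6 there are words $\psi_j$ at scale $\epsilon_j$ with $\psi_j=\psi+O(\epsilon_j)$ near $z_0$. Put
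$$f_j=\delta_\lambda^{-1}\psi_j,\qquad F_j=f_{j-1}\circ\dots\circ f_0.$$
The point $z$ at scale $\epsilon$ and the point $F_j(z)$ at scale $\epsilon_j$ lie on the same leaf of (2).

Choose $\theta$ with $\max(\mu,1/\lambda)<\theta<1$. Let $\mathbb B$ be a ball about $z_0$ of small radius $r$. For $\epsilon\ll r$ and $z\in\mathbb B$, induction gives $|F_j(z)-z_0|\le2r\theta^j$. Hence
$$\mu^{-1}Df_j(F_j(z))=I+O(r\theta^j).$$
It follows that $\Phi_j=\mu^{-j}(F_j-F_j(z_0))$ converges uniformly on $\mathbb B$ to a map $\Phi$. All these maps have derivative within $1/2$ of $I$, so they are injective.

Given $\zeta\in\mathbb C^2\setminus\{0\}$, choose $\chi\in\mathcal H$ fixing $z_0$ with $D\chi(z_0)\zeta=Y(z_0)$. Let $\chi_j\to\chi$ be words at scale $\epsilon_j$, and put $m_j=\lfloor\mu^j\epsilon_j^{-k}\rfloor$. Since $k>c$, we have $m_j\epsilon_j^k\sim\mu^j$. Therefore, uniformly near $z_0$,
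$$G_j:=\chi_j^{-1}\circ g_{\epsilon_j}^{m_j}\circ\chi_j=\mathrm{id}+\mu^j\big(\chi^*Y+o(1)\big).$$
Since $F_j(\mathbb B)$ shrinks to $z_0$,
$$F_j^{-1}G_jF_j=\Phi_j^{-1}\big(\Phi_j+\zeta+o(1)\big)\longrightarrow\Phi^{-1}(\Phi+\zeta)$$
locally uniformly where the limit is defined. The maps on the left preserve area and send each point to a point of its own leaf. So in the chart $\Phi$, every translation is a limit of such maps.

Consequently, each leaf that meets $\mathbb B$ is dense in $\mathbb B$. The indicator function of a measurable invariant set is unchanged by these maps. They preserve measure, so approximation in $L^1$ by continuous functions shows that it is almost everywhere unchanged by their limits. Hence it is almost everywhere constant on $\mathbb B$.

The union $\mathcal W$ of the leaves through $\mathbb B$ therefore has the required properties. The copies of $\mathbb B$ at nearby scales overlap in the original phase space, so $\mathcal W$ does not depend on $\epsilon$. ∎

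### 3.3. Existence of full points

Call a meromorphic line field on $\tilde\Sigma$ *admissible* if dilations and deck transformations preserve it.

**Lemma 8.** *If $\dim\mathfrak g=\infty$, then either $\mathfrak h$ preserves an admissible line field, or the full points form a dense open set.*

*Proof.* Let $\mathfrak k=\mathbb C\mathfrak h$. For a subspace $\mathfrak m\subset\mathfrak k$, let $\langle\mathfrak m\rangle$ be the span of the jets $j^1Y$, $Y\in\mathfrak m$, over the field of meromorphic functions. Choose $\mathfrak m_0$ of finite codimension so that $\mathcal S=\langle\mathfrak m_0\rangle$ has minimal rank. Then $\mathcal S\ne0$. Taking intersections shows that $\mathcal S\subset\langle\mathfrak m\rangle$ for every $\mathfrak m$ of finite codimension. Thus $\mathcal S$ is canonical, so dilations and deck transformations preserve it.

For $X\in\mathfrak k$, the space $\{Y\in\mathfrak m_0:[X,Y]\in\mathfrak m_0\}$ has finite codimension, so its jets span $\mathcal S$. Hence the Lie derivative along $X$ also preserves $\mathcal S$.

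Assume that $\mathfrak h$ preserves no admissible line field. Let $\mathcal S_0$ be the projection of $\mathcal S$ to the tangent bundle, and let $\mathcal S_1\subset\mathfrak{sl}_2$ be the kernel. Then $\mathcal S_0$ has rank two.

If $\mathcal S_1=0$, the fields in $\mathfrak m_0$ satisfy a linear system expressing $DY$ through $Y$. Then $\dim\mathfrak m_0\le2$, which is false.

If $\mathcal S_1$ has rank one or two, then $\mathcal S_1$ or its orthogonal for the trace form is an invariant line, spanned by some $A$. If $A$ is nilpotent, $\ker A$ is an invariant admissible line field. Otherwise, normalize locally so that $\det A=-1$. Then $\mathfrak k$ preserves $A$, and hence the holomorphic metric $(dx\wedge dE)(\cdot,A\,\cdot)$. This gives $\dim\mathfrak k\le3$, which is again false.

So $\mathcal S$ has the full rank five. It remains to pass from complex to real spans. A point $z$ is full exactly when the vectors
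$$\big(j^1X(z),\ \overline{j^1X(z')}\big),\qquad X\in\mathfrak h,$$
span $\mathbb C^{10}$ for $z'=z$. The relevant minors are holomorphic in $(z,\overline{z'})$. By the identity theorem, it suffices to find one pair $(z,z')$ at which the rank is ten.

Fix a generic $z'$. The second component defines a surjection $\mathfrak h\otimes_{\mathbb R}\mathbb C\to\mathbb C^5$. Its kernel maps onto a subspace of $\mathfrak k$ of finite codimension, whose jets span $\mathbb C^5$ at a generic $z$. So the rank is ten. ∎

**Lemma 9.** *Suppose that some $a_j$ is not a polynomial, and use (H). Then $\dim\mathfrak g=\infty$, and $\mathfrak h$ preserves no admissible line field.*

*Proof.* Take the largest such $j$, and put $d=2(N-j)$ and $q=\frac{j+1}N-\frac12$. Expanding (4) in $\epsilon$ gives
$$\log h_\gamma=\epsilon^\kappa\sum_{k\ge0}\epsilon^kX_{H_k},\qquad H_0=A_\gamma E^p.$$
Here $H_1,\dots,H_{d-1}$ and $H_d-B_\gamma a_j(x)E^q$ are polynomials in $x$. The numbers $A_\gamma$ and $B_\gamma$ are the periods of $v\,dy$ and $y^jdy/v$ on
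$$C_\infty:\ v^2=2(1+y^N).$$
On this curve $v\,dy$ is cohomologous to $\frac{2N}{N+2}\,dy/v$. So we can choose $\gamma,\gamma'$ with $A_\gamma\ne0$ and $D=A_\gamma B_{\gamma'}-A_{\gamma'}B_\gamma\ne0$.

Expand $(\operatorname{ad}\log h_\gamma)^m\log h_{\gamma'}$ up to relative order $\epsilon^d$. Each term is an iterated Poisson bracket with at most $d$ entries other than multiples of $E^p$. Each bracket lowers the total degree in $x$ by one. So for large $m$ all terms with polynomial entries vanish. Since $\{E^p,E^p\}=0$, the leading Hamiltonian is
$$\pm p^mA_\gamma^{m-1}D\,a_j^{(m)}(x)\,E^{q+m(p-1)}\neq0.$$
Thus $\dim\mathfrak g=\infty$. Moreover, $\mathbb C\mathfrak h$ contains $X_{E^p}$ and a field $X_{b(x)E^r}$ with $b$ transcendental.

The field $X_{E^p}$ does not preserve $\ker dx$. Any other dilation-invariant line field is locally $\ker df$, with $f=E\varphi(x)$ and $\varphi\ne0$. A field $X$ preserves it when $Xf$ is a function of $f$. For our two fields this means
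$$\varphi'=c_1\varphi^p,\qquad (b\varphi^{-r})'=c_2/\varphi.$$
The first equation gives $\varphi=(c_3x+c_4)^{2N/(N-2)}$. The second then makes $b$ algebraic, a contradiction. ∎

**Lemma 10.** *In scaling (L), $\dim\mathcal P\ge2$, and no admissible line field is preserved by all $X_Z$, $Z\in\mathcal P$.*

*Proof.* We first show that if $Z\in\mathcal P$ spans a line invariant under monodromy, then $Z$ does not depend on $E$. The function $J(E)=Z(1,E)$ has moderate growth, and continuation multiplies it by constants. So $J=c\prod(E-E_i)^{\mu_i}$, a finite product. At infinity $J=O(|E|^p)$, whence $\sum\operatorname{Re}\mu_i\le p$.

At a smooth level, $\mu_i$ is a nonnegative integer. At a singular level, every root of $E_i+V_0(1,\cdot)$ has multiplicity $k\le N-1$, because $V_0\ne y^N$ and $V_0$ has no term in $y^{N-1}$. Rescale $y$ near such a root by $|E-E_i|^{1/k}$. Its contribution to $J'=\oint dy/v$ is then seen to be $O\big(|E-E_i|^{1/k-1/2}\,\big|\log|E-E_i|\big|\big)$. So $J$ has a limit at $E_i$, and either $\mu_i=0$ or
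$$\operatorname{Re}\mu_i\ge\tfrac12+\tfrac1{N-1}>p.$$
Hence all the $\mu_i$ vanish, as claimed. Since the periods $\partial_EZ_\gamma$ of $dy/v$ are not all zero, $\mathcal P$ is not a line.

Now let $\ell$ be an admissible line field preserved by all $X_Z$, and write locally $\ell=\ker df$. Then $\mathcal Ef$ and $X_Zf$ are functions of $f$, and $[\mathcal E,X_Z]=-\kappa X_Z$. If $\mathcal Ef=0$, this gives $X_Zf=0$. Then $X_Z$ is parallel to $\mathcal E$, so $\mathcal EZ=0$, which is false.

We may therefore take $\mathcal Ef=1$, and then $X_Zf=c_Ze^{-\kappa f}$. The subspace $\{c_Z=0\}$ of $\mathcal P$ is nonzero. It consists of functions of $f$ of one fixed weight, so it is a line. This line is determined by $\ell$, so it is invariant under monodromy. By the first part, $\ell=\ker dx$. Invariance of $\ell$ now says that all $\partial_EZ_\gamma$ are independent of $E$. They tend to zero as $E\to\infty$, so they all vanish, a contradiction. ∎

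### 3.4. The finite dimensional case

**Proposition 11.** *In scaling (L), if $\dim\mathfrak g<\infty$, then the equation reduces to one of (6).*

*Proof.* **Step 1: the algebra is abelian.** The leading terms of $\mathbb C\mathfrak g$ form a finite dimensional, positively graded Lie algebra, which has a nonzero center. By Lemma 10 the center cannot span a line field. So it contains two generically independent commuting fields. In coordinates that straighten them, every field of the algebra is constant. Hence the algebra has dimension two and equals $\{X_Z:Z\in\mathcal P\}$.

It follows that every element of $\mathbb C\mathfrak g$ that is $O(\epsilon^{\kappa+1})$ vanishes. Thus $\mathbb C\mathfrak g$ is abelian, the map $\gamma\mapsto\log h_\gamma$ extends linearly to $H_1(C_z,\mathbb C)$, and
$$Z_\gamma\equiv0\quad\Longrightarrow\quad\log h_\gamma=0. \tag{7}$$
The Poisson bracket of a basis of $\mathcal P$ is a nonzero constant, and its weight is $2\tau-\sigma$. So $s=1/2$. We take $\tau=2$, $\sigma=4$ and $\kappa=N+2$.

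**Step 2: $V_0$ is a Chebyshev polynomial.** Let $U=T_N(u)$, where $T_N(\cos\theta)=\cos N\theta$. On the curve $v^2=2w$, $w=e+U$, put
$$R=\frac{(1-u^2)U'+2uw}{N^2(e^2-1)\,v},\qquad \rho=\frac{4-N^2}{4N^2(e^2-1)}.$$
The identities $(1-u^2)U'^2=N^2(1-U^2)$ and $(1-u^2)U''=uU'-N^2U$ give
$$\partial_uR=v^{-3}+\rho v. \tag{8}$$
So the periods $J(e)$ of $v\,du$ satisfy $J''=\rho J$. In particular, the periods for the potential $x^{N/2}T_N(y/\sqrt x)$ span a space of dimension at most two.

Our potential is $V_0=y^N+\sum_{0<2k<N}c_kx^ky^{N-2k}$. For large $E$,
$$Z_\gamma=\sum_{k\ge0}x^kE^{p-2k/N}\oint_\gamma\omega_k,\qquad \omega_k\in H^1(C_\infty).$$
Here $\omega_0$ is a nonzero multiple of $dy/v$, and $\omega_1=c_1y^{N-2}dy/v$. For $2k<N$, the class $\omega_k$ is $c_ky^{N-2k}dy/v$ plus a class determined by $c_1,\dots,c_{k-1}$.

If $c_1=0$, the brackets $\{Z_\gamma,Z_{\gamma'}\}$ tend to zero as $E\to\infty$, contrary to Step 1. So $c_1\ne0$. Since $\dim\mathcal P=2$, all $\omega_k$ lie in the span of $\omega_0$ and $\omega_1$. This determines $c_2,c_3,\dots$ successively from $c_1$. A rescaled Chebyshev potential satisfies the same conditions.

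So, after rescaling $x$ and $y$ and adding a function of $x$ to $V$, we may assume
$$V_0=x^{N/2}T_N(y/\sqrt x).$$
After translating $x$, we may also assume that $V-V_0$ involves only $y,\dots,y^{N-3}$. These changes only conjugate the return maps.

**Step 3: the terms of lower weight.** Write $V_\epsilon=V_0+\sum\epsilon^kW_k$, where $k\le2N-2<2\kappa$.

Move the base point to a branch point of $C_z$, and use the transversal $v=0$. Replace $\epsilon^\kappa$ in (3) by an independent parameter $\hbar$. Then
$$\log h_\gamma=\hbar X_{Z_{\gamma,\epsilon}}+O(\hbar^2),\qquad Z_{\gamma,\epsilon}=\oint_\gamma\sqrt{2(E+V_\epsilon)}\,dy.$$
The involution $\iota:v\mapsto-v$ fixes the transversal and gives $h_{\iota\gamma}(\hbar)=h_\gamma(-\hbar)$. It acts as $-1$ on homology. Hence, for $\hbar=\epsilon^\kappa$,
$$\log h_\gamma=\tfrac12(\log h_\gamma-\log h_{\iota\gamma})=\epsilon^\kappa X_{Z_{\gamma,\epsilon}}+O(\epsilon^{3\kappa}).$$
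By (7), if a complex cycle $\gamma$ annihilates $\omega_0$ and $\omega_1$, then $Z_{\gamma,\epsilon}$ is independent of $z$ modulo $\epsilon^{2\kappa}$. So for the first nonzero $W_k$, the period $\oint_\gamma W_k\,dy/v$ is constant.

Let $x^my^j$ be the monomial of $W_k$ of highest degree in $y$. Since $1\le j\le N-3$, we can choose such a $\gamma$ on which $y^jdy/v$ has nonzero period. Then $\oint_\gamma W_kdy/v\sim cx^mE^{(j+1)/N-1/2}$ as $E\to\infty$, with $c\ne0$. Therefore $m=0$, $j=N/2-1$ and $k=\kappa$.

For even $N$ put $T=T_{N/2}$ and $b=T'$. The polynomial $W_*=x^{(N-2)/4}b(y/\sqrt x)$ has top monomial $y^{N/2-1}$. Since $T_N=2T^2-1$, the form $W_*dy/v$ equals $d\zeta/\sqrt{4\zeta^2+\mathrm{const}}$ with $\zeta=x^{N/4}T$. So its periods are constant. Subtracting a multiple of $W_*$ and repeating the argument shows that $W_\kappa$ is a multiple of $W_*$.

Terms quadratic in the $W_k$ are now $O(\epsilon^{2\kappa})$. So the same argument applies to the remaining $W_k$ and shows that they vanish. Thus $V=V_0+\mathrm{const}\cdot W_*$, with no second term for odd $N$. For $N=3,4,6$ these are the equations (6), up to rescaling.

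**Step 4: no other $N$ occurs.** Suppose that $N\ge5$ and $N\neq6$. Put
$$y=\sqrt x\,u,\qquad t=\frac4{N+2}\,x^{(N+2)/4},\qquad \nu=\frac2{N+2}.$$
In this step write $v=du/dt$ and $e=v^2/2-U$. The equation becomes
$$\frac{dv}{dt}=U'+\frac{\alpha b'-v}{t}+\frac{\nu^2u}{t^2},$$
with a constant $\alpha$. For odd $N$, all terms containing $\alpha$ are omitted.

For $Z\in\mathcal P$, the algebra $\mathbb C\mathfrak g$ contains an element $\epsilon^\kappa X_{\hat Z}$, where $\hat Z=Z+\cdots$ is a series in $\epsilon^\kappa$. By Step 1, all return maps preserve $d\hat Z$. Transporting $\hat Z$ along the leaves gives a formal constant of motion whose differential is single-valued on the curves. By homogeneity it has the form
$$F=tJ(e)+\beta\log t+F_1(u,e)+\frac{F_2(u,e)}t+\frac{F_3(u,e)}{t^2}+\cdots,$$
with $F_2$ and $F_3$ single-valued. Here $J$ is an arbitrary solution of $J''=\rho J$. The condition $dF/du=0$ along solutions gives
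$$\begin{aligned}
\partial_uF_1&=-J/v+(v-\alpha b')J',\\
\partial_uF_2&=-\beta/v+(v-\alpha b')\,\partial_eF_1-\nu^2uJ',\\
\partial_uF_3&=F_2/v+(v-\alpha b')\,\partial_eF_2-\nu^2u\,\partial_eF_1.
\end{aligned} \tag{9}$$
By (8), the first equation gives $\partial_eF_1=J(R-\alpha\rho b)+c(e)$. Define
$$M=(1-u^2)w+4\int_0^uuw\,du,\qquad L=\frac{T}{2(e-1)v},$$
$$H=\frac{M}{N^2(e^2-1)}-\alpha(bR-L)+\tfrac12\alpha^2\rho b^2.$$
Then $\partial_uL=b/v^3$ and $\partial_uH=(v-\alpha b')(R-\alpha\rho b)$.

The classes of $v\,du$ and $du/v$ are independent, because their periods are the $J$ and the $J'$. So single-valuedness of $F_2$ forces $c=\beta=0$, and
$$F_2=JH-\tfrac12\nu^2u^2J'+\tilde c(e).$$

The right side of the third equation in (9), multiplied by $du$, must be exact. Work modulo exact forms and the span of $v\,du$ and $du/v$; this removes $\tilde c$. At a given $e$ the values of $J$ and $J'$ are arbitrary. So the coefficient of $J'$ vanishes:
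$$\Big[(v-\alpha b')H-\frac{\nu^2u^2}{2v}\Big]du\equiv0.$$
The terms odd in $\alpha$ are polynomial in $u$, hence exact. By (8) and integration by parts, the coefficient of $\alpha^2$ is
$$\big(\tfrac12\rho vb^2+bb'R-b'L\big)du\equiv\frac{b^2}{2v^3}du\equiv-\tfrac12b'L\,du.$$
Consequently the polynomial
$$Q=\frac{2wM}{N^2(e^2-1)}-\frac{\nu^2u^2}2-\frac{\alpha^2b'T}{4(e-1)}$$
is a linear combination of $1$, $w$, and the polynomials $2wf'+U'f$ with $f=u^k$, $k\ge0$.

In this list we may replace $w$ by $Nw-uU'$, which has degree $N-2$. The members of the list then have distinct degrees, and their leading coefficients are independent of $e$. So division by them introduces no poles in $e$. The remainder of $Q$ vanishes for $e$ in an open set, hence identically. Taking its residue at $e=-1$ gives
$$wM=2wf'+U'f+c_0+c_1w,\qquad w=U-1,$$
for some polynomial $f$ and constants $c_0,c_1$.

At a double root of $w$ we get $c_0=0$. Hence $(M-c_1)\sqrt w\,du=2\,d(f\sqrt w)$. With $u=\cos\theta$ and $\theta_k=2\pi k/N$, this implies
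$$I_k:=\int_0^{\theta_k}(M-c_1)\sin\tfrac{N\theta}2\,\sin\theta\,d\theta=0.$$
On the other hand, with $r=(N-2)/(N+2)$, at $e=-1$ we have
$$M=\mathrm{const}+\tfrac12\cos N\theta-\tfrac14\big[2\cos2\theta+r\cos(N+2)\theta+r^{-1}\cos(N-2)\theta\big].$$
The integrand of $I_k$ is therefore a combination of the functions $\cos(1+\frac{mN}2)\theta$, $m=\pm1,\pm3$, plus
$$\tfrac1{16}\Big[r\cos(3+\tfrac{3N}2)\theta+(2-r)\cos(3+\tfrac N2)\theta-(2-r^{-1})\cos(3-\tfrac N2)\theta-r^{-1}\cos(3-\tfrac{3N}2)\theta\Big].$$
Integration gives $I_k=(-1)^k(C_1\sin\theta_k+C_3\sin3\theta_k)$, where $C_1$ does not depend on $k$ and
$$8C_3=\frac r{3(N+2)}+\frac1{N+2}+\frac1{N-2}+\frac1{3r(N-2)}>0.$$
Now $0<\theta_1<\theta_2<\pi$ and $\sin3\theta/\sin\theta=4\cos^2\theta-1$. So $I_1=I_2=0$ forces $\theta_1+\theta_2=\pi$, that is, $N=6$. This is a contradiction. ∎

### 3.5. Proof of Theorem 3 and Corollary 4

If some $a_j$ is transcendental, apply Lemma 9, Lemma 8 and Proposition 7. Otherwise use (L). Since the equation is not exceptional, Proposition 11 gives $\dim\mathfrak g=\infty$. Then apply Lemma 10, Lemma 8 and Proposition 7. This proves Theorem 3.

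A meromorphic constant of motion of a nonexceptional equation is constant on $\mathcal W$, hence everywhere. An autonomous equation has the constant of motion $v^2/2-V$.

For the equations (6), the function $y^2$ is meromorphic in $\mathbb C$ for every solution. Near a pole, the corresponding Painlevé equation becomes a regular system in suitable coordinates [11]. Thus $y(0)^2$ is a meromorphic function of the initial point $(x,y,v)$. It is nonconstant and is constant on leaves. ∎

### 3.6. Proof of Theorem 5

The hypotheses exclude (6). So in scaling (L) we have $\dim\mathfrak h=\infty$, and full points are dense. Let $\mathcal W$ and $\mathbb B$ be as in Proposition 7, and put $\mathcal K=\mathbb C^3\setminus\mathcal W$. It suffices to show that $\mathcal K$ consists of at most $N-1$ leaves of the stated kind.

**Step 1: $\mathcal H$ is transitive on $\tilde\Sigma$.** By Nagano's theorem [15], each orbit is a real-analytic immersed submanifold with tangent space $\mathfrak h(z)$. Put $\omega=dy/v$ and $\eta=\partial_xV_0\,dy/v$, so that $X_{Z_\gamma}=(\oint_\gamma\omega,-\oint_\gamma\eta)$. Thus $\mathfrak h(z)$ projects onto the $x$-plane. Since $\tilde\Sigma$ is connected, we need only exclude orbits of real dimension two and three.

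Suppose that $\dim\mathfrak h(z)=2$. Then $\mathfrak h(z)$ contains no nonzero multiple of $\partial_E$, and there are constants $c_1,c_2$ with
$$\oint_\gamma\eta=c_1\oint_\gamma\omega+c_2\overline{\oint_\gamma\omega}\qquad\text{for all loops }\gamma. \tag{10}$$
For a loop around a point at infinity, $Z_\gamma=cx^{s(N+2)/2}$. Its field is a multiple of $\partial_E$, so $c=0$. Hence $\eta$ has no residues.

Take a symplectic homology basis $\gamma_i,\gamma_i'$ of the compactified curve. The Riemann bilinear relation gives
$$\Pi:=\sum_i\{Z_{\gamma_i},Z_{\gamma_i'}\}=\pm2\pi i\sum\operatorname{Res}_\infty\Big(\eta\int\omega\Big)=c_N\,\frac{d}{dx}\big(ax^{2s}\big). \tag{11}$$
Here $ax^{2s}$ is the coefficient of $y^{N-2}$ in $V_0$, and $c_N\ne0$. The field $X_\Pi\in\mathfrak h$ is a multiple of $\partial_E$, so $a(2s-1)=0$. By hypothesis this implies $a=0$, so $\Pi=0$.

Inserting (10) into (11) and using Riemann's inequality gives $c_2=0$. So $\eta-c_1\omega$ is exact. This is impossible, since $\partial_xV_0$ has degree between $1$ and $N-2$ in $y$.

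Suppose next that an orbit is a real hypersurface. Near a Levi-nondegenerate point, the holomorphic fields tangent to it form an algebra of dimension at most eight [1]. So the orbit is Levi-flat, locally $\{\operatorname{Im}f=0\}$ with $f$ holomorphic. For $X\in\mathfrak h$, the function $Xf$ is real on the orbit, hence constant on its complex curves, hence a function of $f$. Thus $\mathfrak h$ preserves $\ker df$ on an open set. This contradicts the density of full points.

**Step 2: the limit points of $\mathcal K$ are equilibria.** Let $\mathcal K_\epsilon$ be $\mathcal K$ at scale $\epsilon$. Let $\mathcal K_0$ be the set of all limits of sequences of points of $\mathcal K_{\epsilon_i}$ with $\epsilon_i\to0$. It is closed and invariant under (3) with $\epsilon=0$. We claim that $v=\partial_yV_0=0$ at every point of $\mathcal K_0$ with $x\ne0$.

First, no point of $\mathcal K_0$ has $z\in\Sigma$. Otherwise $\mathcal K_0$ would contain all of $C_z$. Step 1 and Lemma 6 would then carry points of $\mathcal K_{\epsilon_i}$ into $\mathbb B$, which is impossible.

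Now suppose that $\mathcal K_0$ contains a nonequilibrium point with $x\neq0$ and $z\notin\Sigma$. By hypothesis $C_z$ has at most one node. So its regular part $C'$ is connected and lies in $\mathcal K_0$. Near $z$, the complement of $\Sigma$ is a complex trajectory of $\mathcal E$.

It suffices to find a loop in $C'$ whose return map is $\mathrm{id}+\epsilon^kX+\cdots$, with $X(z)$ not parallel to $\mathcal E$. Indeed, iterating this map $\lfloor t\epsilon^{-k}\rfloor$ times, for small $t>0$, produces a point of $\mathcal K_0$ over $\Sigma$. Since $\mathcal EZ_\gamma$ is a nonzero multiple of $Z_\gamma$, any loop with $Z_\gamma(z)\ne0$ will do.

If there is no such loop, then $v\,dy$ is exact on $C'$. Write $v^2=A^2S$, with $S$ squarefree and $\deg A\le1$. Then $A\sqrt S\,dy=d(f\sqrt S)$ for a polynomial $f$, that is,
$$2AS=2f'S+fS'.$$
So $S$ divides $f$, and $\deg f=\deg A+1$. This forces $\deg A=1$ and $N\le4$.

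For $N=4$, $A$ is proportional to $S'$. Then $V_0$ is even about the node, and its other two critical values coincide, contrary to hypothesis.

For $N=3$, use the loop around infinity. On nearby smooth curves it is a commutator of two generators. So its return map is $\mathrm{id}\pm\epsilon^{2\kappa}X_\Pi+\cdots$, and this formula extends to $z$ by continuity. Here $a\ne0$ and $2s=\deg a_1\ge2$. By (11), $X_\Pi$ is a nonzero multiple of $\partial_E$, as required. The claim follows.

**Step 3: every leaf reaches the region described by (L).** In the original variables, put
$$\Lambda=\max(|y|,|v|^{2/N}),\qquad m=(1+|x|)^s,\qquad \mathcal G=\{\Lambda<C_0m\},$$
with $C_0$ large. We show that every leaf contains points of $\mathcal G$ with $|x|$ arbitrarily large.

Take a point outside $\mathcal G$, over $x_0$. In the variables $u=y/\Lambda$ and $t=\Lambda^{N/2-1}(x-x_0)$, the equation differs from $u''=Nu^{N-1}$ by $O(C_0^{-2})$ on compact sets. The initial data range over a compact set. For the limit equation there are two cases.

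* If the energy is zero, then $u=c(t-t_0)^{-2/(N-2)}$, which decays in every direction.
* If the energy is nonzero, the solution meets $u=0$ transversally. The times at which it does so are invariant under the periods, which span $\mathbb C$ over $\mathbb R$.

In either case we can choose a path ending at a time $t$ with $\operatorname{Re}(te^{-i\arg x_0})\ge2$, where the size is small or $u=0$, respectively. By compactness, finitely many paths, slightly adjusted, serve for all initial data and directions. They also serve for the true equation when $C_0$ is large.

So there is a move along the leaf, of length $O(\Lambda^{1-N/2})$ and with $y=O(\Lambda)$, that increases $|x|$ by at least $\Lambda^{1-N/2}$. It either halves $\Lambda$ or ends on $y=0$. If it starts on $y=0$, we take it to end there.

In the last situation $|E|=\Lambda^N/2$ at both ends, and $dE/dx=-\partial_xV$ gives
$$\frac{|\Delta E|}{|E|}\le \frac{C}{C_0^{2}}\,\frac{\Delta|x|}{1+|x|}.$$
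Hence, for large $C_0$, such a move does not increase $\Lambda/m^{1/2}$. If repeated moves never entered $\mathcal G$, then $m$ and $\Lambda$ would stay bounded while $|x|$ increased by a fixed amount each time. This is absurd. So from each point outside $\mathcal G$, the leaf leads to a point of $\mathcal G$ with larger $|x|$. The same is clear for points of $\mathcal G$.

Suppose that $|x|$ had a finite supremum on the intersection of a leaf with $\mathcal G$. Apply the last statement at a limit point where the supremum is attained. Continuous dependence on initial data gives a contradiction.

**Step 4: conclusion.** Let $u_1,\dots,u_{N-1}$ be the critical points of $U$. Over the universal cover of $\{|x|>R_0\}$, consider the disjoint tubes
$$|y/x^s-u_j|+|v/x^{sN/2}|\le r_0,$$
with $r_0$ small. By Step 2, $\mathcal K$ misses their boundaries when $R_0$ is large. By Steps 2 and 3, each leaf of $\mathcal K$ enters one of them. The corresponding branch therefore continues to the whole cover inside that tube. By Step 2 again, $y/x^s\to u_j$ uniformly.

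The difference $\Delta$ of two such branches in the same tube is polynomially bounded and satisfies
$$\Delta''=q(x)\Delta,\qquad q=x^{s(N-2)}\big(U''(u_j)+o(1)\big),\qquad U''(u_j)\neq0.$$
Cauchy's estimates allow us to apply the Liouville–Green theorem [17, Ch. 6]. In a sector where $\operatorname{Re}\int\sqrt q$ changes sign, there is a basis of solutions asymptotic to $q^{-1/4}\exp(\pm\int\sqrt q)$. Every nonzero combination grows exponentially on some ray, so $\Delta=0$.

Hence $\mathcal K$ has at most $N-1$ leaves. Uniqueness also makes each of these branches single-valued in $x^{1/\sigma}$. Being polynomially bounded, it is given by a convergent Puiseux series. ∎

## 4. Example: the equation (1)

### 4.1. All solutions are dense

**Corollary 12.** *For $n\ge3$, every solution of $y''=y^n-x$ is dense in $\mathbb C^3$.*

*Proof.* After rescaling $y$, we have $V=y^N+cxy$ with $N=n+1$ and $c\ne0$. So Theorem 5 applies, with $s=1/n$. For a suitable determination of $x^{1/n}$, a solution of (1) that is not dense has a convergent expansion beginning with $x^{1/n}$.

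The relation $y^n=x+y''$ determines this expansion:
$$y=x^{1/n}\Big(1-\sum_{k\ge1}b_kx^{-k\varrho}\Big),\qquad \varrho=3-\tfrac1n.$$
Here $\sum b_kx^{-k\varrho}=1-(1-\zeta)^{1/n}$, with
$$\zeta=-\frac{y''}x=\frac{n-1}{n^2}x^{-\varrho}+\sum_{k\ge1}\big(k\varrho-\tfrac1n\big)\big(k\varrho-\tfrac1n+1\big)b_kx^{-(k+1)\varrho}.$$
The Taylor coefficients of $1-(1-\zeta)^{1/n}$ are positive. So $b_1>0$ and $b_{k+1}\ge k^2b_k/n$. The series diverges, a contradiction. ∎

### 4.2. Accumulation of singularities

Filipuk and Halburd [9, Theorem 2] consider equations $y''=P(x,y)$ that satisfy certain resonance conditions; these hold for (1) with $n\ge4$. They prove that a singularity at the end of a path is of one of two kinds. Either it is an algebraic branch point at which $y\to\infty$, or the path has infinite length and its endpoint is an accumulation point of such branch points. They leave open whether the second kind can occur.

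**Theorem 13.** *Let $n\ge4$. Every solution of (1) has a singularity of the second kind over every point $x_*\in\mathbb C$.*

*Proof.* Use scaling (H), so that $V_\epsilon=y^N+c\epsilon^{2n}xy$. With $q=\frac2N-\frac12$,
$$\log h_\gamma=\epsilon^\kappa\big(A_\gamma X_{E^p}+c\epsilon^{2n}B_\gamma X_{xE^q}+O(\epsilon^{2n+1})\big).$$
Up to nonzero factors, $A_\gamma$ and $B_\gamma$ are the periods of $dy/v$ and $y\,dy/v$ on $C_\infty$. Since $N\ge5$, both differentials are holomorphic on the compactification. So $\gamma\mapsto(A_\gamma,B_\gamma)$ maps $H_1(C_\infty,\mathbb R)$ onto $\mathbb C^2$. Thus $\mathfrak h$ contains $\mathbb CX_{E^p}$ and $\mathbb CX_{xE^q}$, and these span the tangent space everywhere.

Let $z_*=(x_*,1)$. Any two points $z,z'$ near $z_*$ are joined by four flows of these fields, run for times $O(|z-z'|)$. By Lemma 6, there is a word that reproduces this motion with error at most $C\epsilon$, for a fixed $C$.

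Suppose that at scale $\epsilon=1/j$ the leaf contains a point within $2C/j$ of $z_*$. By Corollary 12, this holds for a starting value of $j$ as large as we wish. Carry this point along the leaf to within $C/j$ of $\delta_{1+1/j}z_*$. On the way, $x=x_*+O(1/j)$. At scale $1/(j+1)$ the new point is within $2C/(j+1)$ of $z_*$, so the construction can be repeated indefinitely.

Since $\sigma=0$, changes of scale do not affect $x$. The concatenated path therefore converges to $x_*$, and the solution is analytic along it. At the junctions $y=0$, while $|y'|\to\infty$. So the endpoint is a singularity, and it is not of the first kind. ∎

### 4.3. Remaining questions

Some hypothesis is needed in Theorem 5. For example, the solutions of $y'=y^2+x^2$ form an invariant surface of $y''=2y^3+2x^2y+2x$. We have not determined whether $\mathcal W$ has full measure for every nonexceptional equation. Equations with finite fixed singularities are also not treated here.
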